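\documentclass[10pt,leqno,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{questions}[theorem]{Questions}
\numberwithin{equation}{section}

\def\r{\mathbb{R}}
\def\rn{\mathbb{R}^N}
\def\cc{\mathbb{C}}
\def\eps{\varepsilon}
\def\vp{\varphi}
\def\vr{\varrho}
\def\cA{\mathcal{A}}
\def\cH{\mathcal{H}}
\def\cN{\mathcal{N}}
\def\cY{\mathcal{Y}}
\def\cZ{\mathcal{Z}}
\def\fn{\mathfrak{n}}
\def\i{\mathrm{i}}
\def\dist{\mathrm{dist}}

\title{The area of nodal partitions for the Yamabe equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
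We show that, in every dimension $N\geq 3$, the nodal set of a solution to the Yamabe equation on the round sphere with energy $E$ has area at most $C_\eps E^{1+\eps}$ for every $\eps>0$. No assumption is made on symmetry, minimality or concentration. This is an analogue of Yau's nodal conjecture, up to an $\eps$ in the exponent, with the energy in place of the frequency.

The proof rests on a maximum principle with polynomial weights. It implies that, wherever a solution is small, it is exponentially close to the potential of a controlled number of point charges.

The exponent $1$ is optimal. We construct pinwheel solutions whose nodal area is at least proportional to their energy, which is arbitrarily large.
\end{abstract}

\section{Introduction}

A solution to the Yamabe equation that changes sign defines a conformal metric of constant scalar curvature away from its zero set. It therefore cuts the manifold into cells, its nodal domains, and solves the Yamabe problem on each of them. Such metrics appear in the work of Ammann and Humbert \cite{ah}. They are the reason for studying optimal partitions for the Yamabe equation \cite{cfs,cpt,css}.

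On the round sphere $\mathbb S^N$, $N\geq3$, the stereographic projection turns the equation into
\begin{equation}\label{eq:yamabe}
\begin{cases}
-\Delta u=|u|^{2^*-2}u,\\
u\in D^{1,2}(\rn),
\end{cases}
\end{equation}
with $2^*:=\frac{2N}{N-2}$. We call $E(u):=\int_{\rn}|u|^{2^*}$ the \textbf{energy} of $u$. It is the volume of the metric defined by $u$, and it is conformally invariant. We write $Z(u):=\{u=0\}$ for the nodal set.

The positive solutions form a single conformal orbit \cite{cgs}. The remaining ones come in a great variety of shapes \cite{c,cpw,dmpp,d,fp,ls}, and their nodal sets can be singular \cite{chs}. Clapp, Faya and Saldaña \cite{cfs} asked which shapes optimal partitions can have. They found partitions with congruent cells, called pinwheels, and new sign-changing solutions, and they described the regularity of the interface between the cells. Each of these constructions gives information on one family. Here we ask for a constraint on all solutions:
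\begin{center}
\emph{how large can the interface of a nodal partition be, if its energy is given?}
\end{center}
For eigenfunctions of the Laplacian this is the subject of Yau's conjecture, which predicts that the nodal area is at most linear in the frequency. For \eqref{eq:yamabe} it is not clear that there is any bound. The energy controls the potential $|u|^{2^*-2}$ only in the critical space $L^{N/2}$, where the usual doubling inequalities fail because of concentration. In addition, the nonlinearity is not analytic on the nodal set if $N\geq5$.

We prove a bound with the optimal exponent. It holds for the differential inequality
\begin{equation}\label{eq:ineq}
|\Delta u|\leq|u|^{2^*-1}\quad\text{a.e. in }\rn,\qquad u\in D^{1,2}(\rn).
\end{equation}

\begin{theorem}\label{thm:main}
Let $N\geq3$ and $\eps>0$. There is a constant $C=C(N,\eps)$ such that every nontrivial real-valued function $u$ satisfying \eqref{eq:ineq} verifies
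$$\cH^{N-1}\big(Z(u)\cap B_r(x)\big)\leq C\,E(u)^{1+\eps}\,r^{N-1}\qquad\text{for all \ }x\in\rn,\ r>0.$$
\end{theorem}

Two stereographic charts then show that every solution to the Yamabe equation on $\mathbb S^N$ has total nodal area at most $CE^{1+\eps}$, and so do all its conformal images. This applies to every optimal partition that is the nodal partition of a solution, such as those in \cite{css} and \cite[Theorem 1.2$(v)$]{cfs}. The theorem also covers the equation $-\Delta u=K|u|^{2^*-2}u$ for any measurable $K$ with $|K|\leq1$.

The exponent $1$ cannot be lowered. For the next statement we write $\rn\equiv\cc\times\r^{N-2}$.

\begin{theorem}\label{thm:sharp}
Let $N\geq3$. There are $C,c>0$ such that, for every integer $n\geq2$, problem \eqref{eq:yamabe} has a nontrivial solution $u_n$ with
$$u_n(e^{\pi\i/n}z,y)=-u_n(z,y),\qquad E(u_n)\leq Cn,\qquad\cH^{N-1}\big(Z(u_n)\cap B_1(0)\big)\geq cn.$$
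\end{theorem}

Thus the largest nodal area among the solutions of energy at most $E$ is $E^{1+o(1)}$ as $E\to\infty$.

For linear equations, Donnelly and Fefferman \cite{df} proved Yau's conjecture when the coefficients are analytic. For nonanalytic coefficients, Hardt and Simon \cite{hs} bounded the nodal area in terms of the doubling index, and Logunov \cite{l} obtained a polynomial bound. Yau's upper bound is false for smooth metrics, even if a small loss in the exponent is allowed \cite{oa}. So one should not expect Theorem \ref{thm:main} to follow from linear theory alone. Doubling inequalities are known for potentials in $L^t$ with $t>N/2$, see \cite{mz}, but the energy does not control these norms. We know of no earlier bound in the literature for the nodal area of the solutions to \eqref{eq:yamabe} in terms of their energy.

The proof of Theorem \ref{thm:main} has three parts. First, we multiply $u$ by a weight that compensates for its points of concentration, and we show that the product obeys a maximum principle. The weight is the square root of a polynomial of degree roughly $E$. Second, we use that $\Delta u$ is much smaller than $u$ where $u$ is small. There $u$ is very close to a polynomial plus a few multipoles, and such a function changes sign few times on a line. Third, we show that the points where this approximation is not accurate enough form a set of dimension almost $N-1$ at every scale.

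Several ideas are borrowed. The basic estimate is that of Jerison and Kenig \cite{jk}. Weights with prescribed zeros go back to \cite{df2}, and weights adapted to the solution or to the potential to \cite{w,kt}. The model weights that we use are limiting Carleman weights in the sense of \cite{ksu}. The count of sign changes for point charges is due to \cite{bklnz,du,o}. The third part is a variant of Logunov's simplex lemma \cite{l}, organized as in \cite{cn}. The solutions in Theorem \ref{thm:sharp} are obtained by the symmetric minimization of \cite{c,cfs}, with a different circle action.

\begin{questions}
Our method leaves the following points unsettled.
\begin{enumerate}
\item[$(1)$] Does \emph{Theorem \ref{thm:main}} hold with $\eps=0$?
\item[$(2)$] Does it hold for the Yamabe equation on an arbitrary closed manifold?
\item[$(3)$] Is there a similar bound for optimal partitions that are not nodal, such as those with triple junctions?
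\end{enumerate}
\end{questions}

Section \ref{sec:setting} fixes the setting and Section \ref{sec:mp} contains the maximum principle. Theorem \ref{thm:main} is proved in Section \ref{sec:area} and Theorem \ref{thm:sharp} in Section \ref{sec:sharp}.

\section{The conformal setting}\label{sec:setting}

Set $p:=2^*-1$. Until Section \ref{sec:sharp}, a \emph{solution} is a nontrivial function that satisfies \eqref{eq:ineq}, and its energy in a set $U$ is $\int_U|u|^{2^*}$. The class of solutions and the energy are invariant under translations, dilations and Kelvin transforms. Solutions are of class $\mathcal C^1$, and they do not vanish on open sets \cite{jk}. By the standard small-energy estimate, there is $\eps_0=\eps_0(N)>0$ such that
\begin{equation}\label{eq:epsreg}
\sup_{B_r(x)}|u|\leq Cr^{-\frac{N-2}2}\|u\|_{L^{2^*}(B_{2r}(x))}\qquad\text{if the energy of $u$ in $B_{2r}(x)$ is at most }\eps_0.
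\end{equation}

The letters $C,c$ denote positive constants that depend only on $N$. We fix a number $E\geq E(u)$, which we may take as large as we wish in terms of $N$ and $\eps$. We fix $\gamma=\gamma(N)\geq1$, to be chosen in Section \ref{sec:area}, and set
$$L:=\log E,\qquad\delta_1:=2^{-\lceil\gamma\log_2E\rceil},\qquad\delta:=E^{-4}\delta_1,\qquad\Lambda:=\delta^{-4}.$$
Note that $E^{20}\leq\Lambda\leq E^C$. A \emph{dyadic} number is an integer power of $2$.

\subsection{A net for the energy}

A \emph{ring} is the intersection of two sets of the form $\{a|x|^2+b\cdot x+a'>0\}$. Open balls and open spherical shells are rings, and inversions map rings to rings, up to the center of the inversion. The family of rings has finite Vapnik--Chervonenkis dimension.

For such a family and any probability measure, the $\eps$-net theorem of Haussler and Welzl gives, for each $t\geq2$, a set of at most $Ct\log t$ points that meets every member of measure at least $1/t$; see \cite[Theorem 10.2.4]{m}. We apply it to $|u|^{2^*}/E(u)$ and obtain a nonempty finite set $X$ such that
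\begin{equation}\label{eq:net}
\#X\leq CEL,\qquad\text{and $u$ has energy at most $\eps_0$ in every ring disjoint from }X.
\end{equation}
Set $d:=\dist(\,\cdot\,,X)$. By \eqref{eq:epsreg}, $|u|\leq Cd^{-\frac{N-2}2}$.

\subsection{Conformal weights}

For $g\in\rn$ let
$$\Phi_g(x):=\tfrac12\log\big(1+2g\cdot x+|g|^2|x|^2\big).$$
If $g\neq0$, this equals $\log|x+g/|g|^2|$ plus a constant. We have
\begin{equation}\label{eq:jet}
\nabla\Phi_g(0)=g,\qquad\nabla^2\Phi_g(0)=|g|^2I-2g\otimes g.
\end{equation}
A \emph{conformal weight} is a translate of $\sigma(\Phi_g-\Phi_{g'})$, where $g\neq g'$ and $\sigma\in\frac14+\{0,1,2,\ldots\}$.

\begin{lemma}\label{lem:jk}
The following holds if $\eps_0$ is small enough.
\begin{itemize}
\item[$(i)$] Let $u$ have energy at most $\eps_0$ in $B_{2\rho}(x_1)$. Let $\ell$ be a conformal weight with $|\nabla\ell|\leq\Gamma/\rho$ in this ball, where $\Gamma\geq1$. Then
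$$e^{\ell(x_1)}|u(x_1)|\leq C\,\Gamma^N\sup_{\rho/2<|x-x_1|<2\rho}e^\ell|u|.$$
\item[$(ii)$] Let $u$ have energy at most $\eps_0$ in $\{r_-/4<|x|<4r_+\}$, and let $\sigma\in\frac14+\{0,1,2,\ldots\}$. If $2r_-\leq|x_1|\leq r_+/2$, then
$$|x_1|^{\sigma+\frac{N-2}2}|u(x_1)|\leq C(1+\sigma)^N\sup|x|^{\sigma+\frac{N-2}2}|u(x)|,$$
where the supremum is over the two end shells $\{r_-/4<|x|<2r_-\}$ and $\{r_+/2<|x|<4r_+\}$. The value $r_-=0$ is allowed.
\end{itemize}
\end{lemma}

\begin{proof}
Set $2_*:=\frac{2N}{N+2}$. By \cite[Theorem 2.1]{jk},
$$\big\||x|^\sigma v\big\|_{2^*}\leq C\big\||x|^\sigma\Delta v\big\|_{2_*}\qquad\text{for all \ }v\in\mathcal C_c^\infty(\rn\smallsetminus\{0\}),\quad\sigma\in\tfrac14+\tfrac12\mathbb Z,$$
with $C$ independent of $\sigma$. A Kelvin transform preserves both norms and changes $|x|^\sigma$ into a multiple of $(|x-y|/|x-y'|)^\sigma$. So the same inequality holds for the weight $e^\ell$.

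We apply it to $v=\chi u$, where $\chi$ is a cut-off function. By Hölder's inequality the term $\chi\Delta u$ can be absorbed, and we get
$$\|e^\ell\chi u\|_{2^*}\leq C\big\|e^\ell(2\nabla\chi\cdot\nabla u+u\Delta\chi)\big\|_{2_*}.$$
For $(i)$, let $\chi$ pass from $1$ to $0$ in $\{\rho\leq|x-x_1|\leq3\rho/2\}$. On balls of radius $c\rho/\Gamma$ the weight $e^\ell$ is comparable to a constant. On such balls we use \eqref{eq:epsreg} for the left-hand side and the interior gradient estimate for the right-hand side. This gives $(i)$.

The proof of $(ii)$ is the same, with the weight $|x|^\sigma$ and with transitions in $\{r_-/2\leq|x|\leq r_-\}$ and $\{r_+\leq|x|\leq2r_+\}$. The case $r_-=0$ follows by passing to the limit, since $u$ is locally bounded.
\end{proof}

\section{A maximum principle with polynomial weights}\label{sec:mp}

We start with a local statement. Its proof consists in touching the weight from below by a conformal weight.

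\begin{lemma}\label{lem:local}
Let $\theta:=L^{-5}$, $L^{32}\leq\kappa\leq\Lambda$ and $a:=\kappa/\theta$. Let $\vp$ be a smooth function on $B_1(0)$ such that
\begin{itemize}
\item[$(a)$] $\nabla^2\vp(v,v)+\nabla^2\vp(v',v')\geq2\kappa$ for every orthonormal pair $v,v'$,
\item[$(b)$] the derivatives of order $1$, $2$ and $3$ of $\vp-\sigma\Phi_g$ are bounded by $a$, for some $|g|\leq\frac1{10}$ and some $\sigma\in\frac14+\{0,1,2,\ldots\}$ with $\sigma\leq\Lambda$.
\end{itemize}
If a solution $u$ has energy at most $\eps_0$ in $B_1(0)$, then \ $e^{\vp(0)}|u(0)|\leq\frac14\sup_{B_1(0)}e^\vp|u|$.
\end{lemma}

\begin{proof}
If $\sigma<a$, we replace $(\sigma,g)$ by $(\lceil a\rceil+\frac14,0)$. So we may assume that $a\leq\sigma\leq\Lambda^2$ and that $(b)$ holds with $Ca$ instead of $a$. Let $T:=c_1\theta\kappa$, where $c_1>0$ is a small constant that is fixed at the end.

\emph{Step 1. Let $\psi:=\vp-\frac\kappa4|x|^2+\xi\cdot x$ with $|\xi|\leq\kappa$. If $|x_1|\leq\frac14$ and $|\nabla\psi(x_1)|\geq T$, then}
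\begin{equation}\label{eq:step1}
e^{\psi(x_1)}|u(x_1)|\leq\tfrac14\sup_{B_{\theta^2}(x_1)}e^\psi|u|.
\end{equation}
We move $x_1$ to the origin. Up to a constant, this changes $\Phi_g$ into $\Phi_{g_0}$ with $|g_0|\leq1$. Set $\eta:=\nabla\psi(0)$, $\mathbf n:=\eta/|\eta|$ and $h:=\eta/\sigma$. Then $|h-g_0|\leq Ca/\sigma\leq C$. So, on a ball of fixed radius, the second and third derivatives of $\psi-\sigma\Phi_h$ are bounded by $Ca$. Let $H$ be its Hessian at $0$ and define
$$b:=\frac{\frac\kappa2\mathbf n-H\mathbf n}{2|\eta|},\qquad\ell:=\sigma(\Phi_{h+b}-\Phi_b).$$
By \eqref{eq:jet} we have $\nabla\ell(0)=\eta$ and
$$\nabla^2\ell(0)=\sigma\big(|h|^2I-2h\otimes h\big)+2\big((\eta\cdot b)I-\eta\otimes b-b\otimes\eta\big).$$
It follows that $H':=\nabla^2(\psi-\ell)(0)$ satisfies $H'\mathbf n=H\mathbf n+2|\eta|b=\frac\kappa2\mathbf n$. It also follows that $\nabla^2\ell(0)(v,v)+\nabla^2\ell(0)(\mathbf n,\mathbf n)=0$ for every unit vector $v\perp\mathbf n$. Then $(a)$ gives $H'(v,v)+\frac\kappa2\geq\kappa$. Hence $H'\geq\frac\kappa2I$.

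Now $|\eta||b|\leq Ca$, so $\Theta:=1+|h|+|b|\leq C\theta^{-2}/c_1$. By scaling, $|\nabla_g^2\nabla_x^3\Phi_g(x)|\leq C\Theta$ if $|g|\leq\Theta$ and $|x|\leq\frac1{2\Theta}$. As $\Phi_0=0$, for these $x$ we get
$$\sigma\,|\nabla^3(\Phi_{h+b}-\Phi_h-\Phi_b)(x)|\leq C\sigma|h||b|\Theta\leq Ca\Theta.$$
Taylor's formula yields
$$\psi(x)-\psi(0)-\ell(x)\geq\tfrac\kappa8|x|^2\qquad\text{for \ }|x|\leq2\rho,\quad\rho:=cc_1\theta^3.$$
On this ball $|\nabla\ell|\leq\Lambda^3$. So Lemma \ref{lem:jk}$(i)$ gives \eqref{eq:step1} with the factor $\Lambda^Ce^{-\kappa\rho^2/32}$. This factor is less than $\frac14$, because $\kappa\theta^6\geq L^2$.

\emph{Step 2.} If $|\nabla\vp(0)|\geq T$, the lemma follows from Step 1 with $\xi=x_1=0$. Otherwise $\sigma|g|\leq Ca$, and therefore $|\nabla^3\vp|\leq Ca$. Let $\mathbf e$ be a unit eigenvector of $\nabla^2\vp(0)$ for its largest eigenvalue, which is at least $\kappa$. Set
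$$\Psi:=\vp-\tfrac\kappa4|x|^2+3T|\mathbf e\cdot x|,\qquad r:=12T/\kappa=12c_1\theta,$$
and let $x_1$ maximize $e^\Psi|u|$ over $\overline B_r(0)$. We may assume that $u(x_1)\neq0$ and, changing the sign of $\mathbf e$ if necessary, that $\mathbf e\cdot x_1\geq0$.

The function $\psi$ of Step 1 with $\xi=3T\mathbf e$ satisfies $\psi\leq\Psi$, with equality at $x_1$. Moreover,
$$\partial_{\mathbf e}\psi(x_1)\geq3T-T-Car^2\geq T$$
if $c_1$ is small. By Step 1, $e^{\Psi(x_1)}|u(x_1)|\leq\frac14\sup e^\Psi|u|$, with the supremum over $B_{r+\theta^2}(0)$. This supremum must be approached outside $\overline B_r(0)$, where $\Psi\leq\vp$. Since $\Psi(0)=\vp(0)$, the lemma follows.
\end{proof}

Next we build a weight of small degree which obeys a maximum principle at every point.

\begin{proposition}\label{prop:weight}
Let $Y\subset B_\Lambda(0)$ be a finite set that contains $0$ and has diameter at least $1/\Lambda$. Let $k$ be an integer with $L^{40}\,\#Y\leq k\leq E^2$. Then there is a product $W$ of at most $k/L^2$ factors
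$$(r^2+|z-y|^2)^{1/2},\qquad y\in Y,\quad0\leq r\leq\Lambda^{10},$$
with the following property. Set
$$D:=\dist(\,\cdot\,,Y),\qquad\nu:=\tfrac{N-2}2+\tfrac14,\qquad w(z):=|z|^k\,W(z)\,D(z)^\nu.$$
Each $z\in B_\Lambda(0)\smallsetminus Y$ lies in a set $U$, disjoint from $Y$, such that
\begin{equation}\label{eq:mp}
w(z)|u(z)|\leq\tfrac12\sup_Uw|u|
\end{equation}
for every solution $u$ with energy at most $\eps_0$ in $U$. The set $U$ is either the ball $B_{D(z)/L}(z)$ or a spherical shell contained in $B_{2/\Lambda}(y)$ for some $y\in Y$.
\end{proposition}

\begin{proof}
\emph{Step 1. The nodes.} Let $y\in Y$ and let $r$ be dyadic. We call $(y,r)$ \emph{busy} if there is $y'\in Y$ with $\Lambda^{-8}\leq|y-y'|/r\leq\Lambda^8$. Let $Y_r$ be a maximal $r$-separated subset of $\{y:(y,r)\text{ is busy}\}$. The set $\cA$ of \emph{nodes} consists of $P_0:=(0,0)$ and the points $P_j=(y_j,r_j)\in\r^{N+1}$ with $y_j\in Y_{r_j}$. Thus, for every busy pair $(y,r)$ there is a node with $r_j=r$ and $|y_j-y|<r$. We claim that
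\begin{equation}\label{eq:count}
\#\cA\leq CL\,\#Y.
\end{equation}
Order $Y$ by choosing each time a point farthest from the previous ones. This produces nested sets $Y^t\subset Y$, $t>0$, that are $t$-separated and $t$-dense in $Y$.

Given $r$, put $t:=\Lambda^{-8}r/4$ and $t':=5\Lambda^8r$. For $y\in Y_r$, and $y'$ as in the definition of a busy pair, let $\hat y,\hat y'$ be nearest points of $Y^t$. The map $y\mapsto\hat y$ is injective on $Y_r$, and $0<|\hat y-\hat y'|\leq2\Lambda^8r$. If $\hat y\in Y^{t'}$, then $\hat y'\notin Y^{t'}$ and $\hat y'$ determines $\hat y$. Hence $\#Y_r\leq2\,\#(Y^t\smallsetminus Y^{t'})$. Each point of $Y$ is counted for at most $CL$ values of $r$, and \eqref{eq:count} follows.

\emph{Step 2. The multiplicities.} For $j\neq l$ set $t_{jl}:=|P_j-P_l|$. Let $I(j,l)$ consist of $j$, $l$ and all indices $i$ with
$$|y_i-y_j|\leq10r_i\qquad\text{and}\qquad\Lambda^{-4}\leq r_i/t_{jl}\leq10.$$
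Then $\#I(j,l)\leq CL$. Given numbers $m_j\geq1$, define
$$\mu_{jl}:=\sum_{|P_i-P_j|\leq t_{jl}}m_i,\qquad\Sigma_i(m):=\sum_{(j,l)\,:\,i\in I(j,l)}\frac{m_jm_l}{\mu_{jl}}.$$
Ordering the nodes by their distance to $P_j$ shows that $\sum_{l\neq j}m_l/\mu_{jl}\leq\log\sum_im_i$. So $\sum_i\Sigma_i(m)\leq CL^2k$ whenever $\sum_im_i\leq2k$.

Let $K:=\lceil L^{35}\rceil$, $m^0_0:=k$ and $m^0_j:=K$ for $j\neq0$. By \eqref{eq:count}, $K\,\#\cA\leq Ck/L^4$. The continuous map $m\mapsto m^0+4L^{-9/2}\Sigma(m)$ therefore sends the simplex
$$\Big\{m\geq m^0:\ \sum_i(m_i-m_i^0)\leq\frac k{4L^2}\Big\}$$
into itself. We take a fixed point and round its coordinates up. This multiplies $\Sigma_i$ by at most $4$. We obtain integers $m_i\geq m_i^0$ with
\begin{equation}\label{eq:masses}
\sum_im_i\leq k+k/L^2\qquad\text{and}\qquad m_i\geq L^{-9/2}\,\Sigma_i(m)\quad\text{for every }i.
\end{equation}
Set $s_j(x):=(r_j^2+|x-y_j|^2)^{1/2}$ and $\vp:=\sum_jm_j\log s_j$, and define $W$ by $e^{\vp(x)}=|x|^kW(x)$.

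From now on we fix $z$ and a point $y\in Y$ nearest to it, and we write $D_0:=|z-y|$.

\emph{Step 3. The case where $\Lambda^{-4}\leq|y-y'|/D_0\leq\Lambda^4$ for some $y'\in Y$.} We take $U:=B_{D_0/L}(z)$ and verify the hypotheses of Lemma \ref{lem:local}. We use $z$ as the origin and $D_0/L$ as the unit of length. Write $s_j:=s_j(z)$, $g_j:=(z-y_j)/s_j^2$ and $\kappa_j:=r_j^2/s_j^4$. Then $s_j\geq D_0=L$, and
\begin{equation}\label{eq:sj}
\log s_j(x)-\log s_j=\tfrac12\log\big(1+2g_j\cdot x+(|g_j|^2+\kappa_j)|x|^2\big).
\end{equation}
The Hessian of this function at the origin is $|g_j|^2I-2g_j\otimes g_j+\kappa_jI$. Its trace over any $2$-plane is at least $2\kappa_j$. The same computation applies at every point of $U$, so $(a)$ holds with $\kappa:=\frac1{16}\sum_jm_j\kappa_j$.

The pair $(y,r)$ is busy for every dyadic $r\in[D_0/2,\Lambda^3D_0]$. In particular there is a node with $r_j$ and $s_j$ comparable to $D_0$. Hence $L^{32}\leq\kappa\leq\Lambda$.

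The total multiplicity is at most $2E^2$. So the pigeonhole principle gives $R_1\in[\Lambda D_0,\Lambda^2D_0]$ such that
$$\sum_{s_j\leq3R_1}m_j\leq2\tau,\qquad\text{where \ }\tau:=\sum_{j\in J}m_j,\quad J:=\{j:s_j\leq R_1\}.$$
Then $\mu_{jl}\leq2\tau$ for all $j\neq l$ in $J$. We claim that, if $j\neq l$ are in $J$ and $s_j\leq s_l$, then
\begin{equation}\label{eq:pair}
|g_j-g_l|\leq C\,r_i/s_i^2\qquad\text{for some \ }i\in I(j,l).
\end{equation}
The inversion of $\r^{N+1}$ centered at $(z,0)$ shows that $|g_j-g_l|\leq t_{jl}/(s_js_l)\leq2/s_j$. There are three possibilities.
\begin{itemize}
\item If $t_{jl}\geq s_j$, take a node with $r_i\in[s_j,2s_j)$ and $|y_i-y|<r_i$. Then $i\in I(j,l)$ and $s_i\leq3r_i$.
\item If $t_{jl}<s_j$ and $\max\{r_j,r_l\}\geq t_{jl}/2$, then $s_l\leq2s_j$, and we take $i=j$ or $i=l$.
\item Otherwise $t_{jl}<s_j$ and $|y_j-y_l|\geq t_{jl}/2$. So there is a node with $r_i\in[t_{jl},2t_{jl})$ and $|y_i-y_j|<r_i$. Then $i\in I(j,l)$ and $s_i\leq5s_j$.
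\end{itemize}
In each case \eqref{eq:pair} holds. Let $g:=\tau^{-1}\sum_{j\in J}m_jg_j$. From \eqref{eq:pair} and \eqref{eq:masses} we get
$$\sum_{j\in J}m_j|g_j-g|^2=\frac1{2\tau}\sum_{j,l\in J}m_jm_l|g_j-g_l|^2\leq C\sum_i\Sigma_i(m)\kappa_i\leq CL^{9/2}\kappa.$$
We now estimate derivatives of order $1$ to $3$ on $U$. By \eqref{eq:sj}, those of $\log s_j(\cdot)-\Phi_{g_j}$ are at most $C\kappa_j$. Those of $\sum_{j\in J}m_j(\Phi_{g_j}-\Phi_g)$ are at most $C\sum_{j\in J}m_j|g_j-g|^2$, because the linear terms of the expansion around $g$ cancel. The nodes outside $J$ contribute at most $C\sum_{j\notin J}m_j/s_j\leq C$. So $(b)$ holds with $\sigma:=\tau+\frac14$.

Since $D$ varies on $U$ by a factor $1+O(1/L)$, Lemma \ref{lem:local} gives \eqref{eq:mp}.

\emph{Step 4. The remaining case.} Let $\alpha\geq0$ be the largest distance from $y$ to a point of $Y$ that is less than $D_0$. Then $\alpha<\Lambda^{-4}D_0\leq\Lambda^{-3}$. As the diameter of $Y$ is at least $1/\Lambda$, there is a next distance $\beta$, and $\Lambda^4D_0<\beta\leq2\Lambda$. We take
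$$U:=\{\Lambda\alpha<|x-y|<\beta/\Lambda^2\}$$
and write $t:=|x-y|$. On $U$ we have $s_j(x)=(r_j^2+t^2)^{1/2}(1+O(1/\Lambda))$ if $|y_j-y|\leq\alpha$, and $s_j(x)=s_j(y)(1+O(1/\Lambda))$ otherwise. The total multiplicity is less than $\Lambda$. Therefore, on $U$, $w^2$ is comparable to $t^{2\nu}P(t)$, where $P$ is a constant multiple of $\prod_{|y_j-y|\leq\alpha}(r_j^2+t^2)^{m_j}$.

Choose dyadic numbers $r_-\in[\Lambda^2\alpha,2\Lambda^2\alpha)$ and $r_+\in(\beta/(2\Lambda^3),\beta/\Lambda^3]$. The pairs $(y,r_\pm)$ are busy, so $P$ contains the factors $(r_\pm^2+t^2)^K$. Let $P_1$ be obtained from $P$ by replacing $(r_-^2+t^2)^K$ by $t^{2K}$ and $(r_+^2+t^2)^K$ by $r_+^{2K}$. If $\alpha=0$, we put $r_-:=0$ and make only the second replacement.

Then $P(D_0)\leq CP_1(D_0)$, while $P_1\leq(4/5)^KP$ on the two end shells of Lemma \ref{lem:jk}$(ii)$. Furthermore $P_1=\sum_{i\leq\Lambda}a_it^{2i}$ with $a_i\geq0$. We apply Lemma \ref{lem:jk}$(ii)$ with $\sigma=i+\frac14$ to each term and obtain
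$$w(z)|u(z)|\leq C\sum_i\sqrt{a_i}\,D_0^{i+\nu}|u(z)|\leq\Lambda^C(4/5)^{K/2}\sup_Uw|u|.$$
This gives \eqref{eq:mp} and completes the proof.
\end{proof}

We return to the solution $u$ and its net $X$. Put $R:=400N^2$ and $G:=\{d\geq\delta\}$. For $r\geq\delta_1/2$ define
$$M(x,r):=\log\max_{G\cap\overline B_r(x)}|u|,\qquad\fn(x,r):=L^{40}\big(2+\#(X\cap\overline B_r(x))\big).$$
The set $G\cap B_r(x)$ has interior points, so $M(x,r)$ is finite. By \eqref{eq:epsreg}, $M\leq CL$.

\begin{proposition}\label{prop:growth}
There is a constant $C_0$ with the following property. Let $|x|\leq R$ and $\delta_1/2\leq r_1\leq r_2$, where $r_2\leq2R$ or $r_2=\infty$. Let $\fn(x,2r_2)\leq k\leq E^2/2$, and set $\tilde r_i:=(1+C_0/L)r_i$. Then there are points $y_1,\ldots,y_m\in X$, not necessarily distinct, with $m\leq Ck/L^2$, such that
$$\log|u(y)|-k\log|y-x|+\sum_{j=1}^m\log|y-y_j|\leq\max_{i=1,2}\big(M(x,\tilde r_i)-k\log\tilde r_i\big)+\frac{Ck}L$$
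whenever $r_1\leq|y-x|\leq\min\{r_2,2R\}$. If $r_2=\infty$, the term $i=2$ is omitted.
\end{proposition}

\begin{proof}
Rounding $k$ up changes both sides by at most $CL\leq Ck/L$, so we assume that $k$ is an integer. We use the inversion $z=(y-x)/|y-x|^2$, and we denote by $u^*$ the corresponding Kelvin transform of $u$. Let $Y$ consist of $0$, one point of norm $1/\Lambda$, and the images of the points $y\in X$ with $r_1/2\leq|y-x|\leq2r_2$. Let $w$ be given by Proposition \ref{prop:weight} and set
$$F(y):=w(z)|u^*(z)|=|y-x|^{N-2-k}\,W(z)D(z)^\nu\,|u(y)|.$$

Let $A:=\{r_1\leq|y-x|\leq r_2\}$. Let $S$ be the union of $A$ and the closures of those components of $\{d<2\delta\}$ that meet $A$. These components have diameter at most $4\delta\,\#X\leq\delta_1/E$. The function $F$ is continuous, and it tends to $0$ at infinity. So it attains a positive maximum over $S$ at a point $y_0\notin X$.

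Let $U$ be the set that Proposition \ref{prop:weight} assigns to the image of $y_0$, and let $U'$ be its preimage. It is connected and contained in $\{r_1/2<|y-x|<2r_2\}$. Hence it is disjoint from $X$, and it carries energy at most $\eps_0$ by \eqref{eq:net}. By \eqref{eq:mp} there is $y'\in U'$ with $F(y')>F(y_0)$. Necessarily $y'\notin S$.

This excludes the case $|y_0-x|\geq8R$, in which $r_2=\infty$ and $U'\subset A$. It also excludes that $U'\subset\{d<2\delta\}$, since $U'$ would then lie in the component of $y_0$. In particular $U$ is not a shell. Consequently
$$U'\subset B_\rho(y_0)\quad\text{with \ }\rho\leq C\min\{d(y_0),|y_0-x|\}/L,\qquad\text{and}\qquad d(y_0)\geq\tfrac32\delta.$$
It follows that $y'\in G$ and that $\big||y'-x|/r_i-1\big|\leq C_0/L$ for $i=1$ or $i=2$. Each factor of $W$ is at most $\Lambda^C$ at the image of $y'$. Therefore
$$\max_A\log F\leq\log F(y')\leq M(x,\tilde r_i)-k\log\tilde r_i+Ck/L.$$

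It remains to bound $F$ from below. Let $r_1\leq|y-x|\leq2R$ and $y_*\in Y$. If $y_*$ is the image of a point $y_j\in X\cap B_{4R}(x)$, then $\min\{1,|z-y_*|\}\geq c|y-y_j|$. Otherwise $|z-y_*|\geq c$. Moreover, $D(z)^\nu\geq\prod_{y_*\in Y}\min\{1,|z-y_*|\}^N$. So $WD^\nu\geq e^{-Ck/L^2}\prod_{j=1}^m|y-y_j|$ with $m\leq Ck/L^2$, and the statement follows.
\end{proof}

\begin{corollary}\label{cor:growth}
Let $Q_0:=[0,1]^N$ and $x\in Q_0$.
\begin{itemize}
\item[$(i)$] If $\delta_1\leq t_1\leq t_2\leq t_3\leq1$ and $\fn(x,2t_3)\leq k\leq E^2/2$, then $\Psi(t):=M(x,t)-k\log t$ satisfies
$$\Psi(t_2)\leq\max\{\Psi(t_1),\Psi(t_3)\}+Ck/L.$$
\item[$(ii)$] $M(0,R)\leq M(x,\delta_1)+L^{43}E$.
\item[$(iii)$] If $\delta_1\leq r\leq4\sqrt N$ and $k:=\fn(x,30r)$, there are $y_1,\ldots,y_m\in X$, with $m\leq k$, such that
$$|u(y)|\prod_{j=1}^m|y-y_j|\leq e^{M(x,20r)+Ck}\qquad\text{for all \ }y\in B_{4r}(x).$$
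\end{itemize}
\end{corollary}

\begin{proof}
If $y\in G$, the sum in Proposition \ref{prop:growth} is at least $-Ck/L$.

$(i):$ \ Take $\tilde r_1=t_1$ and $\tilde r_2=t_3$. The proposition bounds $\log|u(y)|-k\log t_2$ as required for all $y\in G\cap\overline B_{t_2}(x)$ with $r_1\leq|y-x|\leq r_2$. For the other points of this set the bound follows from the definition of $\Psi(t_1)$ or $\Psi(t_3)$.

$(ii):$ \ Take $\tilde r_1=\delta_1$, $r_2=\infty$ and $k=L^{40}(2+\#X)\leq CL^{41}E$.

$(iii):$ \ Apply the proposition with $r_1=2r$ and $r_2=10r$, at a center whose distance from $x$ is $6r$.
\end{proof}

\section{The area of the nodal set}\label{sec:area}

For a cube $Q$ of side $s(Q)$ and a function $v$, set
$$\cN(v,Q):=\sup_{x\in Q,\ r\leq s(Q)}\log\frac{\sup_{B_{10Nr}(x)}|v|}{\sup_{B_r(x)}|v|}.$$
This doubling index does not increase when $Q$ is replaced by a subcube. We use the following facts from the linear theory.

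\begin{lemma}\label{lem:linear}
There are positive constants $c_*,c_2,\cN_0,\alpha_0$ and a dyadic number $\mathsf B$ with $\mathsf B^{c_2/2}\geq2$, depending only on $N$, with the following property. Let $v\not\equiv0$ solve $\mathrm{div}(a\nabla v)=0$ in $400NQ$, where $\frac14\leq a\leq4$ and $s(Q)|\nabla a|\leq c_*$. Then
\begin{itemize}
\item[$(i)$] $\cN(v,Q)\leq C+C\log\big(\sup_{300NQ}|v|/\sup_{3Q}|v|\big)$,
\item[$(ii)$] if $Q$ is divided into $\mathsf B^N$ equal subcubes $q$, fewer than $\mathsf B^{N-1-c_2}$ of them satisfy $\cN(v,q)\geq\max\{\frac12\cN(v,Q),\cN_0\}$,
\item[$(iii)$] $\cH^{N-1}(Z(v)\cap Q)\leq C(1+\cN(v,Q))^{\alpha_0}s(Q)^{N-1}$.
\end{itemize}
\end{lemma}

Statement $(i)$ is the almost monotonicity of the doubling index \cite{gl}, and $(ii)$ is \cite[Lemma A]{lm}. Statement $(iii)$ is Logunov's polynomial bound \cite{l}, which follows from $(ii)$ and \cite{hs}.

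The next lemma is the place where the superlinear form of \eqref{eq:ineq} replaces analyticity.

\begin{lemma}\label{lem:approx}
Let $x\in Q_0$, $\delta_1\leq r\leq4\sqrt N$ and $\omega:=-M(x,20r)$. Assume that
$$L^4\,\fn(x,30r)\leq\tau\leq\frac\omega{2N}.$$
Then there is a function $h$, continuous on $\rn\smallsetminus X$, such that $|u-h|\leq e^{-\omega-\tau}$ on $G\cap B_r(x)$ and $h$ changes sign at most $C\tau$ times on every line that misses $X$.
\end{lemma}

\begin{proof}
Let $y_1,\ldots,y_m$ be given by Corollary \ref{cor:growth}$(iii)$. Then $m\leq\tau/L^4$. Set
$$\lambda:=\frac{p-1}{2p},\qquad T:=\{y\in B_{4r}(x):|u(y)|>e^{-(1-\lambda)\omega}\}.$$
On $T$ we have $\prod_j|y-y_j|\leq e^{-\lambda\omega/2}$.

For $n=1,2,4,\ldots$, with $n\leq m$, let $\rho_n:=\exp(-\omega/(nL^2))$. Note that $\rho_n\leq e^{-L^2}$. We claim that for each $y\in T$ there is an $n$ such that $B_{\rho_n}(y)$ contains at least $n$ of the points $y_j$, counted with multiplicity. Otherwise, the $i$-th smallest of the distances $|y-y_j|$ would be at least $\rho_n$ for $n\leq i<2n$. Their product would then be at least $e^{-C\omega/L}$, which is false.

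For each $n$ we take a maximal $2\rho_n$-separated set of such points $y$. It has at most $m/n$ elements. We conclude that $T$ is covered by balls $B_{3\rho_n}(\xi)$ with $\xi\in X$, at most $m/n$ of them for each $n$.

Since $r\geq E^4\delta$, the region $\{3r<|y-x|<4r\}$ contains a concentric shell of thickness $\delta$ on which $d\geq2\delta$. Let $\chi$ be a cut-off function that passes from $1$ to $0$ across this shell. Then
$$-\Delta(\chi u)=-\chi1_T\Delta u-\chi1_{T^c}\Delta u+f,$$
where $f$ is supported in the shell. The gradient estimate gives $|f|\leq E^Ce^{-\omega}$. On $B_r(x)$, $u$ is the sum of the Newtonian potentials of these three terms.

The potential of the second term is at most $Ce^{-p(1-\lambda)\omega}=Ce^{-\omega-2\omega/(N-2)}\leq Ce^{-\omega-4\tau}$.

The potential of $f$ is harmonic in $B_{3r}(x)$ and bounded by $E^Ce^{-\omega}$. On $B_r(x)$ it differs by at most $e^{-\omega-2\tau}$ from its Taylor polynomial of degree $C\tau$.

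For the first term, we split $T$ into disjoint pieces contained in the balls $B_{3\rho_n}(\xi)$. On each piece we replace the kernel $|y-y'|^{2-N}$ by its Taylor polynomial in $y'$ at $\xi$, of degree $K_n:=\lceil6nL^2\rceil$. If $y\in G$, the error in the kernel is at most
$$C\delta^{2-N}(C\rho_n/\delta)^{K_n}\leq C\delta^{2-N}e^{-3\omega}.$$
As $\int_T|\Delta u|\leq CE$, the total error is at most $e^{-2\omega}$.

So $u$ differs on $G\cap B_r(x)$ by at most $e^{-\omega-\tau}$ from a function
$$h(y)=P(y)+\sum_iP_i(\partial)|y-\xi_i|^{2-N},\qquad\xi_i\in X,$$
with $\deg P\leq C\tau$ and $\sum_i(1+\deg P_i)\leq CL^3m\leq\tau$. Lemma \ref{lem:charges} below bounds its sign changes.
\end{proof}

This approximation does not detect the zeros near which $|u|$ is much smaller than its maximum on the ball. We now count the balls that contain such points.

\begin{lemma}\label{lem:steep}
Let $\eps>0$, $L^{49}\leq\omega\leq E^{3/2}$ and $\delta_1\leq r\leq\vr\leq1$. Let $\cY\subset Q_0$ be contained in a ball of radius $\vr$. Assume that every $x\in\cY$ satisfies
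$$\fn(x,2\vr)\leq\frac\omega{L^2},\qquad M(x,\delta_1)\geq-2\omega,\qquad M(x,40r)\geq M(x,\delta_1)+\frac\omega{16N}.$$
If $E$ is large enough, then $\cY$ can be covered by $E^\eps(\vr/r)^{N-1}$ balls of radius $r$.
\end{lemma}

\begin{proof}
We fix a large number $A=A(N,\eps)$. Set $k_i:=(1+A^{-4})^i\omega/L^2$ for $0\leq i\leq I$, where $I$ is chosen so that $10\omega\leq k_I\leq20\omega$. Then $I\leq CA^4\log L$.

For $x\in\cY$ choose $t_i=t_i(x)\in[\delta_1,\vr]$ at which $M(x,t)-k_i\log t$ is within $1$ of its infimum over this interval. Corollary \ref{cor:growth}$(i)$ implies, for $\delta_1\leq t\leq t'\leq\vr$, that
\begin{equation}\label{eq:slopes}
\begin{aligned}
M(x,t')-M(x,t)&\geq k_i\log(t'/t)-Ck_i/L&&\text{if \ }t_i\leq t,\\
M(x,t')-M(x,t)&\leq k_i\log(t'/t)+Ck_i/L&&\text{if \ }t'\leq t_i.
\end{aligned}
\end{equation}
The third hypothesis gives $t_0<40r$, because $k_0\log(\vr/\delta_1)\leq C\omega/L$. The second hypothesis and the bound $M\leq CL$ give $t_I>\vr/2$.

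Let $s_j:=A^{-j}\vr$, and let $J$ be the largest index with $s_J\geq r$. The \emph{type} of $x$ is the list that records, for each $i$, which interval $(s_{j+1},s_j]$ contains $t_i(x)$. There are at most $(CL)^{I+1}$ types, and we consider the points of one of them.

Call $j$ \emph{free} if $40r\leq s_j$, $s_{j-5}\leq\vr/2$, and no $t_i$ lies in $(s_{j+1},s_{j-5}]$. All but at most $6I+14$ of the indices $0\leq j<J$ are free. If $j$ is free, there is an $i$, depending only on $j$ and the type, such that $t_i\leq s_{j+1}$ and $t_{i+1}>s_{j-5}$. We take $s_j$ as the unit of length. Then \eqref{eq:slopes} gives, with $k:=k_i$,
\begin{equation}\label{eq:pinch}
\big|M(x,t')-M(x,t)-k\log(t'/t)\big|\leq kA^{-3}\qquad\text{for \ }1\leq t\leq t'\leq A^5.
\end{equation}

Let $\cY'$ be the set of points of the given type that lie in a ball of radius $1$, and let $x,x'\in\cY'$. We use \eqref{eq:pinch} at both points, together with $M(x',A^4)\leq M(x,A^4+2)$, to get
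$$M(x',A-A^{-1})\leq M(x,A)+k\log\big((1+2A^{-4})(1-A^{-2})\big)+2kA^{-3}<M(x,A).$$
Let $y\in G\cap\overline B_A(x)$ be a point where $M(x,A)$ is attained. We have shown that $|y-x'|>A-A^{-1}$ for every $x'\in\cY'$, including $x'=x$. Squaring this inequality yields
$$(x'-x)\cdot\frac{y-x}{|y-x|}\leq\frac4A\qquad\text{for all \ }x'\in\cY'.$$
Thus every point of $\cY'$ lies within $4/A$ of the boundary of the convex hull of $\cY'$. It follows that $\cY'$ is covered by $CA^{N-1}$ balls of radius $1/A$, with $C$ independent of $A$.

If $j$ is not free, $CA^N$ balls are enough. We iterate from $j=0$ to $j=J$ and sum over the types. Then $\cY$ is covered by at most
$$(CL)^{I+1}\,C^{J+1}\,A^{6I+14+N}\,(\vr/r)^{N-1}$$
balls of radius $r$. Since $J\leq CL/\log A$, we can fix $A$ so that $C^{J+1}\leq E^{\eps/2}$. The other two factors in front of $(\vr/r)^{N-1}$ are $E^{o(1)}$ as $E\to\infty$.
\end{proof}

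\begin{proof}[Proof of Theorem \ref{thm:main}]
The Sobolev inequality gives $E(u)\geq c$. So, by scale invariance, it suffices to prove that $\cH^{N-1}(Z\cap Q_0)\leq L^CE^{1+\eps}$ for large $E\geq E(u)$, where $Z:=Z(u)$.

\emph{Step 1. Reduction to a counting problem.} A \emph{Whitney cube} is a maximal dyadic cube $Q\subset Q_0$ with $\dist(Q,X)\geq K_0s(Q)$, where $K_0$ is a large constant. These cubes cover $Q_0\smallsetminus X$, and at most $C\,\#X$ of them have a given side.

On $500NQ$ we have $-\Delta u=Vu$ with $|V|\leq CK_0^{-2}s(Q)^{-2}$. If $K_0$ is large, this equation has a solution $f$ on $400NQ$ with $\frac12\leq f\leq2$ and $s(Q)|\nabla f^2|\leq c_*$. Then $v:=u/f$ solves $\mathrm{div}(f^2\nabla v)=0$. So Lemma \ref{lem:linear} applies to $Q$ and to its subcubes $q$, and we write $\cN(q):=\cN(v,q)$.

We rescale $u$ and $X$ so that $Q$ becomes $Q_0$. Corollary \ref{cor:growth}$(ii)$ and Lemma \ref{lem:linear}$(i)$ then give
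\begin{equation}\label{eq:doubling}
\cN(Q)\leq E^2\qquad\text{for every Whitney cube }Q.
\end{equation}
Let $\delta_2:=E^{-1-\alpha_0}$. We discard three families of cubes.
\begin{itemize}
\item The Whitney cubes with $s(Q)<\delta_2$. By \eqref{eq:doubling} and Lemma \ref{lem:linear}$(iii)$, their total nodal area is at most $CE^{2+2\alpha_0}\delta_2^{N-1}\leq C$.
\item The other Whitney cubes with $\sup_{3Q}|u|>e^{-L^{50}}$. Since $|u|\leq E^C$ on $300NQ$, they have $\cN(Q)\leq CL^{50}$. Their total nodal area is at most $L^C\,\#X\leq L^CE$.
\item We divide each remaining Whitney cube into dyadic cubes of side $\delta_1$, called \emph{atoms}. We discard the atoms with $\cN(q)\geq\cN_0$.
\end{itemize}
To estimate the last family, subdivide $Q$ $j$ times as in Lemma \ref{lem:linear}$(ii)$. Consider a chain of nested cubes that ends in a cube of index at least $\cN_0$. By \eqref{eq:doubling}, the index is halved at most $3L$ times along the chain. At every other step the chain passes through one of the few subcubes counted in that lemma. So the number of such chains is at most
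$$2^j\,\mathsf B^{3L(1+c_2)}\,\mathsf B^{(N-1-c_2)j}\leq E^C\,\mathsf B^{(N-1-c_2/2)j}.$$
By Lemma \ref{lem:linear}$(iii)$, the discarded atoms have total nodal area at most $E^C(\delta_1/\delta_2)^{c_2/2}$, where $C$ does not depend on $\gamma$. We fix $\gamma\geq2+\alpha_0$ so large that this is at most $1$.

Let $\cZ$ be the set of centers of the remaining atoms that meet $Z$. Each of these atoms has nodal area at most $C\delta_1^{N-1}$. So it suffices to show that
\begin{equation}\label{eq:goal}
\#\cZ\leq L^CE^{1+\eps}\,\delta_1^{1-N}.
\end{equation}
For $x\in\cZ$ set $\omega(x):=-M(x,\delta_1)$. Then $d(x)\geq\delta_2$ and $\omega(x)\geq L^{50}$.

\emph{Step 2. If $x_0$, $r$ and $\tau$ satisfy the hypotheses of Lemma \ref{lem:approx}, then}
\begin{equation}\label{eq:localcount}
\#\big\{x\in\cZ:\ |x-x_0|\leq r/2,\ \ \omega(x)\leq-M(x_0,20r)+\tau/2\big\}\leq C\tau(r/\delta_1)^{N-1}.
\end{equation}
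We may assume that $r\geq3\sqrt N\delta_1$. Let $x$ belong to this set, let $q$ be its atom, and take $y\in q\cap Z$. Since $\cN(q)<\cN_0$, the suprema of $|v|$ over $B_{\delta_1/4}(y)$ and over $B_{10N\delta_1}(y)$ are comparable to $e^{-\omega(x)}$.

We apply Harnack's inequality to the nonnegative solutions $\sup_{B_{\delta_1/2}(y)}(\pm v)\mp v$. It shows that both suprema $\sup_{B_{\delta_1/2}(y)}(\pm v)$ are at least $ce^{-\omega(x)}$. By the gradient estimate, $3q$ contains two balls of radius $c\delta_1$ on which $u\geq ce^{-\omega(x)}$ and $u\leq-ce^{-\omega(x)}$ respectively. The function $h$ of Lemma \ref{lem:approx} has the same sign as $u$ on each of them.

Consider the motion-invariant measure on the space of lines. The lines that meet both balls have measure at least $c\delta_1^{N-1}$, and $h$ changes sign inside $3q$ on each of them. The lines that meet $B_r(x_0)$ have measure $Cr^{N-1}$, and almost every one carries at most $C\tau$ sign changes. As the cubes $3q$ have bounded overlap, \eqref{eq:localcount} follows.

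\emph{Step 3. Proof of \eqref{eq:goal}.} Let $E_*:=L^{46}E$. By Corollary \ref{cor:growth}$(ii)$,
$$\omega(x)\leq-M(0,R)+E_*\qquad\text{for all \ }x\in\cZ.$$
If $M(0,R)\leq-4NE_*$, then \eqref{eq:localcount} with $x_0=0$, $r=4\sqrt N$ and $\tau=2E_*$ gives \eqref{eq:goal}. So we assume from now on that $\omega(x)\leq CE_*$ for all $x\in\cZ$.

We attach three dyadic numbers to each $x\in\cZ$:
\begin{itemize}
\item the number $\omega$ with $\omega\leq\omega(x)<2\omega$;
\item the largest $\vr\leq1$ with $\fn(x,100\vr)\leq\omega/L^5$, which satisfies $\vr\geq c\delta_2$ because $d(x)\geq\delta_2$;
\item the largest $r\in[\delta_1,\vr]$ with $M(x,20r)\leq-\omega(x)+\frac\omega{16N}$, or $r:=\delta_1$ if there is none.
\end{itemize}
There are at most $CL^3$ triples $(\omega,\vr,r)$. We fix one, and let $\cZ'$ be the corresponding subset of $\cZ$. We count its points in three stages.

First, $\cZ'$ is covered by $L^CE/\omega$ balls of radius $\vr$. If $\vr=1$, this holds because $\omega\leq CE_*$. If $\vr<1$, then $\overline B_{200\vr}(x)$ contains at least $\omega/(2L^{45})$ points of $X$ for every $x\in\cZ'$. So a $\vr$-separated subset of $\cZ'$ has at most $CL^{45}\,\#X/\omega$ elements.

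Second, the part of $\cZ'$ in each of these balls is covered by $E^\eps(\vr/r)^{N-1}$ balls of radius $r$. This is clear if $r=\vr$. If $r<\vr$, the maximality of $r$ gives $M(x,40r)>-\omega(x)+\frac\omega{16N}$, and Lemma \ref{lem:steep} applies.

Third, each ball of radius $r$ contains at most $C\omega(r/\delta_1)^{N-1}$ points of $\cZ'$. This is clear if $r=\delta_1$. Otherwise, we split the ball into $C$ sets of diameter at most $r/2$. In each of them let $x_0\in\cZ'$ maximize $\omega(x)$. Then $-M(x_0,20r)\geq\omega/2$, and \eqref{eq:localcount} with $\tau:=\frac\omega{8N}$ counts all points of $\cZ'$ in that set.

Multiplying the three bounds we obtain
$$\#\cZ'\leq\frac{L^CE}\omega\cdot E^\eps\Big(\frac\vr r\Big)^{N-1}\cdot C\omega\Big(\frac r{\delta_1}\Big)^{N-1}\leq L^CE^{1+\eps}\delta_1^{1-N}.$$
This proves \eqref{eq:goal} and the theorem.
\end{proof}

It remains to prove the fact used in Lemma \ref{lem:approx}. For point charges, sharp bounds of this kind were obtained in \cite{bklnz,du,o}, and we claim no novelty for it. We include a proof because we need it for multipoles.

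\begin{lemma}\label{lem:charges}
Let $P,P_1,\ldots,P_s$ be real polynomials with $1+\deg P+\sum_i(1+\deg P_i)\leq n$. Then
$$h(y):=P(y)+\sum_iP_i(\partial)|y-\xi_i|^{2-N}$$
changes sign at most $4n$ times on any line that misses the points $\xi_i$.
\end{lemma}

\begin{proof}
We may assume that the line is $\r\times\{0\}$. For $b>0$ set $K(t;a,b):=((t-a)^2+b^2)^{-\frac{N-2}2}$.

Consider first a combination $H=\sum_{j=1}^mc_jK(\,\cdot\,;a_j,b_j)$, with distinct pairs $(a_j,b_j)$ and $c_j\neq0$. It is the restriction to the line of the potential $v$ of charges $c_j$ spread uniformly over the spheres $\{a_j\}\times b_j\mathbb S^{N-2}$. We regard $v$ as a function on the closed half-plane $\{(t,\rho):\rho\geq0\}$. It tends to $0$ at infinity and to $\pm\infty$ at the points $(a_j,b_j)$. By the maximum principle, each nodal domain contains one of these points. So there are at most $m$ nodal domains.

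Suppose that $H$ alternates in sign at $t_1<\cdots<t_l$, and list the nodal domains that contain these points. Consecutive entries of the list are different. By the Jordan curve theorem, it has no subsequence of the form $\Omega,\Omega',\Omega,\Omega'$ with $\Omega\neq\Omega'$. A list in $m$ symbols with these two properties has length at most $2m-1$. Hence $H$ changes sign at most $2m-2$ times.

Now, if $\xi=(a,\xi')$ and $b=|\xi'|$, then $|y-\xi|^{2-N}=K(t;a,b)$ on the line. Moreover $K_{aa}+K_{bb}+\frac{N-2}bK_b=0$. So the $i$-th multipole is a combination of the functions $\partial_a^jK$ and $\partial_a^j\partial_bK$ with $j\leq\deg P_i$. Using difference quotients, we see that it is a limit of combinations of $2(1+\deg P_i)$ kernels.

For $t<a$, the functions $\partial_a^j(a-t)^{2-N}$ with $j\leq\deg P$ have $(1-t/a)^{2-N-\deg P}P(t)$ in their span. Letting $a\to\infty$, we find that on any compact interval $P$ is a limit of combinations of $1+\deg P$ kernels.

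So on compact intervals $h$ is a pointwise limit of combinations of at most $2n$ kernels. The number of sign changes cannot increase in the limit.
\end{proof}

\section{Pinwheel solutions with large nodal sets}\label{sec:sharp}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
We work on $\mathbb S^N\subset\cc\times\cc\times\r^{N-3}$. Let $\mathscr D_n$ be the space of functions $v\in H^1(\mathbb S^N)$ such that
$$v(e^{\i t}z_1,e^{\i nt}z_2,y)=v(z_1,z_2,y)\quad\text{for all }t\in\r,\qquad v(z_1,-z_2,y)=-v(z_1,z_2,y).$$
Let $S_n$ be the infimum over $\mathscr D_n\smallsetminus\{0\}$ of the quotient
$$\|v\|_{2^*}^{-2}\int_{\mathbb S^N}\Big(|\nabla v|^2+\tfrac{N(N-2)}4v^2\Big).$$

This infimum is attained. If $N=3$, all orbits of the circle action are infinite, so $\mathscr D_n$ embeds compactly into $L^{2^*}$ \cite{hv}. If $N\geq4$, we argue as in \cite{c,cfs}. We project stereographically from a fixed point of the action. The action becomes linear, and its orbits are either circles or fixed points.

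By \cite{li}, a normalized minimizing sequence has a nonzero weak limit after translations by points $x_j$ and dilations by factors $r_j$. The distance from $x_j$ to the fixed-point space is $O(r_j)$, since otherwise the symmetry would produce arbitrarily many disjoint copies of the limit. So we may take $x_j$ in the fixed-point space, and then the rescaled sequence has the same symmetries. The Brezis--Lieb lemma shows that its limit is a minimizer.

By the principle of symmetric criticality, a multiple $v_n$ of the minimizer solves the Yamabe equation on $\mathbb S^N$. Its energy is $S_n^{N/2}$.

To estimate $S_n$, we fix a nontrivial function $\chi\in\mathcal C_c^\infty(0,1)$ and take
$$v(z_1,z_2,y):=n\,\mathrm{Re}(\overline z_1^{\,n}z_2)\,\chi\big(n^2(|z_2|^2+|y|^2)\big).$$
This function belongs to $\mathscr D_n$. It is supported in a tube of volume at most $Cn^{1-N}$, on which $|z_1|^n\geq c$. Moreover $|v|\leq C$, $|\nabla v|\leq Cn$ and $\int|v|^{2^*}\geq cn^{1-N}$. Hence
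$$S_n\leq Cn^{3-N}\,n^{(N-1)(N-2)/N}=Cn^{2/N},$$
and the energy of $v_n$ is at most $Cn$.

The two symmetries together give $v_n(e^{\pi\i/n}z_1,z_2,y)=-v_n(z_1,z_2,y)$. We project stereographically from a point with $z_1=0$. This produces a solution $u_n$ of \eqref{eq:yamabe} with the same energy and with $u_n(e^{\pi\i/n}z,y)=-u_n(z,y)$.

So $u_n$ has at least $2n$ zeros on every circle $\{(e^{\i t}z,y):t\in\r\}$ with $z\neq0$. The map $(z,y)\mapsto(|z|,y)$ is $1$-Lipschitz and sends $B_1(0)$ onto a half-ball of $\r^{N-1}$. The integral of the number of preimages in $Z(u_n)\cap B_1(0)$ is at most the $\cH^{N-1}$-measure of that set \cite[2.10.11]{f}. Therefore $\cH^{N-1}(Z(u_n)\cap B_1(0))\geq cn$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ah} B. Ammann, E. Humbert: The second Yamabe invariant. J. Funct. Anal. 235 (2006).

\bibitem{bklnz} G. Binyamini, A. Kiro, A. Logunov, D. Novikov, D. Zakharov: Estimating the number of real zeros of linear combinations of radicals of polynomials. arXiv:2609.02871.

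\bibitem{cgs} L. Caffarelli, B. Gidas, J. Spruck: Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth. Comm. Pure Appl. Math. 42 (1989).

\bibitem{cn} J. Cheeger, A. Naber: Lower bounds on Ricci curvature and quantitative behavior of singular sets. Invent. Math. 191 (2013).

\bibitem{chs} X. Chen, J. Holmer, S. Shen: Conformal soliton resolution for the 3D energy-critical wave equation: elliptic and geometric equivalences. arXiv:2612.11685.

\bibitem{c} M. Clapp: Entire nodal solutions to the pure critical exponent problem arising from concentration. J. Differential Equations 261 (2016).

\bibitem{cfs} M. Clapp, J. Faya, A. Saldaña: Optimal pinwheel partitions for the Yamabe equation. Nonlinearity 37 (2024).

\bibitem{cpt} M. Clapp, A. Pistoia, H. Tavares: Yamabe systems, optimal partitions, and nodal solutions to the Yamabe equation. arXiv:2106.00579.

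\bibitem{cpw} M. Clapp, A. Pistoia, T. Weth: An upper bound for the least energy of a nodal solution to the Yamabe equation on the sphere. arXiv:1910.05797.

\bibitem{css} M. Clapp, A. Saldaña, A. Szulkin: Phase separation, optimal partitions, and nodal solutions to the Yamabe equation on the sphere. arXiv:1910.07101.

\bibitem{dmpp} M. del Pino, M. Musso, F. Pacard, A. Pistoia: Large energy entire solutions for the Yamabe equation. J. Differential Equations 251 (2011).

\bibitem{d} W.Y. Ding: On a conformally invariant elliptic equation on $\r^n$. Comm. Math. Phys. 107 (1986).

\bibitem{df} H. Donnelly, C. Fefferman: Nodal sets of eigenfunctions on Riemannian manifolds. Invent. Math. 93 (1988).

\bibitem{df2} H. Donnelly, C. Fefferman: Nodal sets for eigenfunctions of the Laplacian on surfaces. J. Amer. Math. Soc. 3 (1990).

\bibitem{du} X. Duan: Critical points of line restrictions of signed point-charge potentials. arXiv:2608.28376.

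\bibitem{f} H. Federer: Geometric Measure Theory. Springer, 1969.

\bibitem{fp} J.C. Fernández, J. Petean: Low energy nodal solutions to the Yamabe equation. J. Differential Equations 268 (2020).

\bibitem{gl} N. Garofalo, F.-H. Lin: Monotonicity properties of variational integrals, $A_p$ weights and unique continuation. Indiana Univ. Math. J. 35 (1986).

\bibitem{hs} R. Hardt, L. Simon: Nodal sets for solutions of elliptic equations. J. Differential Geom. 30 (1989).

\bibitem{hv} E. Hebey, M. Vaugon: Sobolev spaces in the presence of symmetries. J. Math. Pures Appl. 76 (1997).

\bibitem{jk} D. Jerison, C.E. Kenig: Unique continuation and absence of positive eigenvalues for Schrödinger operators. Ann. of Math. 121 (1985).

\bibitem{ksu} C.E. Kenig, J. Sjöstrand, G. Uhlmann: The Calderón problem with partial data. Ann. of Math. 165 (2007).

\bibitem{kt} H. Koch, D. Tataru: Carleman estimates and unique continuation for second-order elliptic equations with nonsmooth coefficients. Comm. Pure Appl. Math. 54 (2001).

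\bibitem{ls} Y. Li, L. Sun: Planar doubling nodal solutions to the Yamabe equation with maximal rank. arXiv:2604.02978.

\bibitem{li} P.-L. Lions: The concentration-compactness principle in the calculus of variations. The limit case, Part 1. Rev. Mat. Iberoamericana 1 (1985).

\bibitem{l} A. Logunov: Nodal sets of Laplace eigenfunctions: polynomial upper estimates of the Hausdorff measure. Ann. of Math. 187 (2018).

\bibitem{lm} A. Logunov, E. Malinnikova: Quantitative propagation of smallness for solutions of elliptic equations. Proceedings of the ICM 2018; arXiv:1711.10076.

\bibitem{mz} E. Malinnikova, J. Zhu: Doubling inequalities and propagation of smallness for Schrödinger equations with singular potentials. arXiv:2609.12192.

\bibitem{m} J. Matoušek: Lectures on Discrete Geometry. Springer, 2002.

\bibitem{o} G. Oliveira: Critical points of point charge potentials along lines. arXiv:2609.00336.

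\bibitem{oa} OpenAI: Power-law violations of Yau's nodal upper bound. Preprint, 2026, github.com/openai/math.

\bibitem{w} T. Wolff: A property of measures in $\r^N$ and an application to unique continuation. Geom. Funct. Anal. 2 (1992).

\end{thebibliography}

\end{document}
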